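\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\mult}{{\rm mult}}
\newcommand{\vol}{{\rm vol}}

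\begin{document}
\title[]{Small points, entropy and preperiodic curves of polynomial endomorphisms of $\A^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the dynamical Manin--Mumford and Bogomolov conjectures for curves in $\A^3$, for every regular polynomial endomorphism defined over $\Qb$: a curve with infinitely many points of canonical height tending to zero is preperiodic. Nothing is assumed on the dynamics at infinity. The main tool holds in every dimension. It is a lower bound, deduced from the entropy of an equilibrium measure, for the number of conditions needed to make a polynomial vanish to high order along a branch at infinity of the iterated curve. We contradict this bound by a study of invariant valuations.
\end{abstract}

\tableofcontents

\section{Introduction}
A polynomial endomorphism $f$ of $\A^N$ of degree $d\geq 2$ is \emph{regular} if it extends to an endomorphism of $\P^N$. It then preserves the hyperplane at infinity $H_\infty$ and induces an endomorphism $\overline f$ of it. We start from the following question.

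\begin{que}\label{que}
Let $f$ be a regular endomorphism of $\A^N$ and let $C\subseteq \A^N$ be an irreducible curve containing infinitely many preperiodic points. Is $C$ preperiodic?
\end{que}

This is a case of Zhang's dynamical Manin--Mumford conjecture \cite{Zh}. It matters that $C$ is affine.

\begin{exe}\label{exe}
Let $E$ be an elliptic curve with complex multiplication. Let $\alpha,\beta$ be endomorphisms of $E$ of the same degree $\geq 2$, such that $\alpha/\beta$ is not a root of unity. The diagonal of $E^2$ contains infinitely many preperiodic points of $\alpha\times\beta$, but it is not preperiodic \cite{GTZ}. By \cite{Fak}, an iterate of $\alpha\times \beta$ extends to some $\P^{N-1}$, and this extension is the map at infinity of a homogeneous regular endomorphism of $\A^N$. So the answer can be negative for curves in $H_\infty$.
\end{exe}

Let $f$ be defined over $\Qb$, with canonical height $\hat h$. We say that a curve \emph{has small points} if it contains a sequence of distinct algebraic points $z_n$ with $\hat h(z_n)\to 0$. The main result of this paper answers Question \ref{que} over $\Qb$ in dimension three, in the stronger Bogomolov form.

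\begin{thm}\label{main}
Let $f$ be a regular endomorphism of $\A^N$ over $\Qb$, with $N\leq 3$. For an irreducible curve $C\subseteq\A^N$, the following are equivalent:
\begin{enumerate}
\item[(i)] $C$ contains infinitely many preperiodic points;
\item[(ii)] $C$ has small points;
\item[(iii)] $C$ is preperiodic.
\end{enumerate}
\end{thm}

The implication (i)$\Rightarrow$(ii) is trivial, and (iii)$\Rightarrow$(i) follows from \cite{Fak}. One step of the proof of (ii)$\Rightarrow$(iii) holds in all dimensions.

\begin{thm}\label{surface}
Let $f$ be a regular endomorphism of $\A^N$ over $\Qb$, with $N$ arbitrary. If an irreducible curve $C\subseteq \A^N$ has small points and is not preperiodic, then the Zariski closure of $\bigcup_{n\geq0} f^n(C)$ has dimension at least $3$.
\end{thm}

Xie \cite[Sections 5 and 6]{Xie} bounded the degrees of periodic curves, and classified the plane maps having infinitely many of them, under conditions on $\overline f$. With Theorem \ref{main}, his results apply to all curves with small points.

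\begin{cor}
Let $f$ be a regular endomorphism of $\A^N$ over $\Qb$.
\begin{enumerate}
\item[(i)] If $N=3$ and no periodic point of $\overline f$ is critical, then every curve in $\A^3$ with small points is sent by an iterate of $f$ onto a line or a conic.
\item[(ii)] If $N=2$, $\overline f$ has no exceptional point, and $f$ is not homogeneous at any point, then the curves with small points lie in finitely many grand orbits.
\end{enumerate}
\end{cor}

\subsection{Earlier work}
The closest result is due to Dujardin, Favre and Ruggiero \cite{DFR}. They treat $N=2$, over any field of characteristic zero, when $C$ has a point at infinity which is not eventually superattracting. They show that the Green functions are harmonic along $C$ where they are positive, and deduce that a branch of $C$ is a superstable manifold. Near a superattracting point at infinity the Green function is pluriharmonic, so harmonicity along $C$ gives no local information. We keep their first step (Lemma \ref{harm}) and replace the second by a global argument.

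Other known cases include split maps of $(\P^1)^N$ \cite{GNY}, lifts of Frobenius \cite{XieF} and automorphisms of H\'enon type \cite{GZ}. Gauthier and Taflin \cite{GT} obtained uniform statements for general pairs of a map and a subvariety.

\subsection{The strategy}
Assume that $C$ has small points and is not preperiodic. We follow one branch at infinity of $f^n(C)$, and we choose weights on the coordinates which fit its growth as well as possible. There are then two steps.
\begin{enumerate}
\item[(1)] Many linear conditions are needed to make a polynomial vanish to high order along the branch (Theorem \ref{count}). Indeed, suitable level sets of the Green function on $f^n(C)$ equidistribute towards the equilibrium measure of the leading part of $f$. Since this measure has maximal entropy, the level sets contain many separated orbits. By the Schwarz lemma, a polynomial of high vanishing order is small on all of them.
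\item[(2)] Few conditions are needed, because the weights are optimal. This is algebraic geometry. It is done in Section \ref{secsurf} when the orbit of $C$ is dense in a surface, and in Section \ref{secthree} when it is dense in $\A^3$.
\end{enumerate}

Step (1) is related to the theorem of Lopes \cite{Lop} that the equilibrium measure of a rational map is a harmonic measure essentially only for polynomials. It uses Yuan's small sections \cite{Yuan}, the Green matrix of Cantor and Rumely \cite{Rum}, and Katok's way of counting orbits \cite{Kat}. Step (2) uses the valuative methods of Favre and Jonsson \cite{FJ03,FJ07}, and the recent theorem \cite{LM} that totally invariant subvarieties of projective space are linear.

\begin{rem}
We do not answer Question \ref{que} for $N\geq 4$, nor for maps which are not defined over $\Qb$. Step (1) has no restriction on the dimension, but Step (2) relies on the geometry of surfaces.
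\end{rem}

\section{Curves with small points}\label{secarith}
From now on, $f$ is a regular endomorphism of $\A^N$ over $\Qb$, and $C$ is an irreducible curve which has small points and is not preperiodic.

\subsection{The orbit of the curve}
For large $n_0$, the components of the Zariski closure of $\bigcup_{n\geq n_0}f^n(C)$ are permuted cyclically by $f$. Replacing $C$ by an image and $f$ by an iterate, we may assume that the closure $Z\subseteq\A^N$ of the orbit of $C$ is irreducible, of dimension $k\geq 2$, and that $C$ meets the normal locus of $Z$. Let $A$ be the coordinate ring of the normalization of $Z$.

Let $\sC$ be the smooth projective model of $C$, with points at infinity $q_1,\dots,q_r$. Let $\gamma$ be the natural map from $\sC$ to the normalization of $\overline Z$, and set $\gamma_n:=f^n\circ\gamma$. By \cite{BGT}, the set of times at which an orbit of a continuous map of a Noetherian space lies in a closed set is a finite union of arithmetic progressions and a set of density zero. Hence
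\begin{equation}\label{dml}
\{n\geq 0\mid Q\circ\gamma_n=0\}\text{ has density zero for every }Q\in A\setminus\{0\}.
\end{equation}
In what follows we may always replace $f$ by an iterate and $\gamma$ by some $\gamma_n$. We work over a totally imaginary number field $K$, enlarged when needed, and write $n_v=[K_v:\Q_v]$ for a place $v$. At finite places we use Berkovich spaces and the potential theory of \cite{Thu}.

Let $G_v=\lim d^{-n}\log^+\|f^n\|_v$. For $Q\in A$, let $\|Q\|_v$ be the supremum of $|Q|_v$ over $\{G_v=0\}$. It is finite, and it is at most $1$ for almost all $v$. Let $e_j$ be the intersection multiplicity of $\gamma$ with $H_\infty$ at $q_j$.

\begin{lem}\label{harm}
The points $\gamma(q_j)$ are preperiodic, and $G_v\circ\gamma$ is harmonic where it is positive, for every $v$.
\end{lem}
\proof[Proof of Lemma \ref{harm}]
This is the argument of \cite[Section 1]{DFR}. By \cite{CLT}, the canonical height of $\overline C$ is, up to normalization of the two terms,
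$$\sum_j e_j\hat h(\gamma(q_j))+\sum_v n_v\int (G_v\circ\gamma)\,dd^c(G_v\circ\gamma).$$
All terms are nonnegative, and the sum vanishes by Zhang's inequality on successive minima \cite{Zh}.
\endproof

So we may assume that the points $\gamma(q_j)$ are fixed. Choose a local parameter $t_j$ at $q_j$ such that $\gamma=b_jt_j^{-e_j}+\cdots$ in $\A^N$, where $b_j\neq 0$ is fixed by the homogeneous part of degree $d$ of $f$. Then, for all $v$,
\begin{equation}\label{normal}
G_v\circ\gamma=-e_j\log|t_j|_v+o(1)\quad\text{at }q_j.
\end{equation}

\subsection{The Green matrix}
Let $g_{j,v}$ be the Green function of $\{G_v\circ\gamma>0\}$ with pole at $q_j$. By Lemma \ref{harm}, $G_v\circ\gamma=\sum_j e_jg_{j,v}$. Set $\Gamma_v(i,j):=g_{i,v}(q_j)$ for $i\neq j$, and let $\Gamma_v(j,j)$ be the value of $g_{j,v}+\log|t_j|_v$ at $q_j$. The matrix $\Gamma_v$ is symmetric, and it is zero for almost all $v$. Set $\Gamma:=\sum_vn_v\Gamma_v$.

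Join $i$ and $j$ when $i\neq j$ and $\Gamma(i,j)>0$. Let $J$ be the connected component of $1$ in this graph. \emph{From now on all indices $j$ of branches lie in $J$.} Set
$$e:=\sum_{j}e_j,\qquad u_v:=\sum_{j}e_jg_{j,v}.$$
The set $\{u_v>0\}$ is a union of components of $\{G_v\circ\gamma>0\}$, on which $u_v=G_v\circ\gamma$.

For $s\geq 0$, let $g^s_{j,v}$, $\Gamma^s_v$ and $\omega^s_{j,v}$ be the Green functions, the Green matrix, and the harmonic measures at the $q_j$, of the set $\{u_v>s\}$. Set $\omega^s_v:=e^{-1}\sum_je_j\omega^s_{j,v}$. Since $u_v-s=\sum_j e_jg_{j,v}^s$, Equality (\ref{normal}) gives
\begin{equation}\label{row}
\sum_{i\in J}e_i\Gamma^s_v(i,j)=-s.
\end{equation}
The function $g_{1,v}-g_{1,v}^s$ is harmonic on $\{u_v>s\}$. Evaluating it at the $q_j$, we get
\begin{equation}\label{meang}
\int g_{1,v}\,d\omega_v^s=s/e.
\end{equation}

For a function $F$ on $\sC$, let $k_j(F)\in\Z\cup\{-\infty\}$ be its pole order at $q_j$.

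\begin{lem}\label{green}
Let $Q\in A$. There is a constant $C_Q$ with the following property. Assume that $Q\circ\gamma_n\neq0$, and write $Q\circ\gamma_n=c_jt_j^{-k_j}+\cdots$ with $c_j\neq 0$. Then:
\begin{enumerate}
\item[(i)] $|k_j/e_j-k_1/e_1|\leq C_Q$ for all $j\in J$;
\item[(ii)] $\sum_j\frac{e_j}{e}\log|c_j|_v\leq \int\log|Q\circ\gamma_n|_v\,d\omega_v^s-\frac se\sum_jk_j$ for all $v$ and $s\geq0$.
\end{enumerate}
\end{lem}
\proof[Proof of Lemma \ref{green}]
The function $\log|Q\circ\gamma_n|_v-\sum_ik_ig^s_{i,v}$ is subharmonic on $\{u_v>s\}$, including at the $q_j$. Hence
$$\log|c_j|_v-\sum_i k_i\Gamma^s_v(i,j)\leq\int\log|Q\circ\gamma_n|_v\,d\omega_{j,v}^s.$$
Averaging over $j$ and using (\ref{row}) gives (ii).

Now take $s=0$ and sum over $v$. By the product formula, the numbers $\sum_ik_i\Gamma(i,j)$ are at least $-\sum_vn_v\log^+\|Q\|_v$. Their sum with the weights $e_j$ is zero, so they are bounded independently of $n$. The matrix $\Gamma|_{J\times J}$ is irreducible, has nonnegative entries off the diagonal, and kills the positive vector $(e_j)$. So its kernel is spanned by $(e_j)$, and (i) follows.
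\endproof

\subsection{Limit degree functions}\label{seclimit}
For $Q\in A$ set $\xi_n(Q):=k_1(Q\circ\gamma_n)/(e_1d^n)$. Then $\xi_{n+1}=T\xi_n$, where $T\xi(Q):=d^{-1}\xi(Q\circ f)$. The closure of $\{\xi_n\}$ for pointwise convergence is a compact metrizable space. By a \emph{limit measure} we mean an accumulation point of the measures $\frac1L\sum_{n<L}\delta_{\xi_n}$. It is $T$-invariant.

A nonzero function on $\sC$ has as many zeros as poles. So, if $B$ is a divisor at infinity and $Q$ is a section of $DB$, then either $\xi_n(Q)=-\infty$ or $|\xi_n(Q)|\leq C_BD$. By (\ref{dml}), for every limit measure and almost every $\xi$, the function $-\xi$ is a real valuation on $A$, and
\begin{equation}\label{lower}
|\xi(Q)|\leq C_BD\quad\text{for every nonzero section $Q$ of $DB$.}
\end{equation}
If all limit measures are the Dirac mass at one point, then $\xi_n$ converges to this point along a set of density one.

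\section{A lower bound from entropy}\label{secentropy}
\subsection{Weighted systems}
Let $x_1,\dots,x_M\in A$ and let $a_1,\dots,a_M\in\frac1\ell\Z$ be weights, of any sign. In this section, \emph{homogeneous} means homogeneous for these weights, $a(\sigma)$ is the weight of a homogeneous $\sigma\in\Qb[x_1,\dots,x_M]$, and \emph{degree} is the usual degree. We assume:
\begin{enumerate}
\item[(W1)] $x_i\circ f=f_i(x)$, where $f_i$ is a polynomial of degree at most $d$ whose monomials have weight at most $da_i$;
\item[(W2)] $k_j(x_i\circ\gamma_n)\leq a_ie_jd^n$ for all $i$, all $j\in J$ and all $n$.
\end{enumerate}
Let $g_i$ be the part of weight $da_i$ of $f_i$, and $g=(g_1,\dots,g_M)$. For homogeneous $\sigma$, set
$$\tau_n(\sigma):=a(\sigma)d^n-k_1(\sigma\circ\gamma_n)/e_1\in\tfrac1{\ell e_1}\Z_{\geq0}\cup\{\infty\}.$$
This is the normalized vanishing order of $\sigma$ along the branch. It is additive on products, and it satisfies the ultrametric inequality on each weight. The terms of $\sigma\circ f^i-\sigma\circ g^i$ have lower weight. Hence
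\begin{equation}\label{shift}
\min\{\tau_{n+i}(\sigma),d^n/\ell\}=\min\{\tau_n(\sigma\circ g^i),d^n/\ell\}.
\end{equation}
By (W2) and the maximum principle,
\begin{equation}\label{bound}
|x_i\circ\gamma_n|_v\leq\|x_i\|_v\exp(a_id^nu_v)\quad\text{on }\{u_v>0\}.
\end{equation}

Let $p_n\in\A^M(K)$ be the point whose $i$-th coordinate is the coefficient of $t_1^{-a_ie_1d^n}$ in $x_i\circ\gamma_n$. We call it the \emph{leading point}. We have $p_{n+1}=g(p_n)$, and $\tau_n(\sigma)>0$ if and only if $\sigma(p_n)=0$. By (\ref{bound}) and (\ref{normal}), $p_n$ has bounded height. So \emph{the leading point is preperiodic for $g$.}

We say that we have a \emph{weighted system} if moreover there is an irreducible subvariety $Z_0\subseteq\A^M$ of dimension $k$, with homogeneous ideal $I_0$, such that:
\begin{enumerate}
\item[(W3)] $g(Z_0)\subseteq Z_0$, and the homogenization of $g$ in degree $d$ is a morphism on the closure $\overline{Z_0}\subseteq\P^M$;
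\item[(W4)] $\liminf \tau_n(\sigma)/d^n>0$ for homogeneous $\sigma\in I_0$, and there is a set $\sN$ of density one along which $\tau_n(\sigma)/d^n\to0$ for every homogeneous $\sigma\notin I_0$.
\end{enumerate}

\begin{thm}\label{count}
Fix a weighted system and $\eta>0$. There are a homogeneous polynomial $\sigma_*\notin I_0$ and an integer $m_0$ such that the following holds for every $m\geq m_0$ and all sufficiently large $n\in\sN$. Set
$$\Delta_n:=1+\max_{0\leq i\leq m}\tau_{n+i}(\sigma_*).$$
Let $V$ be the space of polynomials of degree at most $m^2d^m$, and let $W_n$ be the span of the homogeneous $\sigma\in V$ with $\tau_n(\sigma)\geq m^3\Delta_n$. Then
$$\dim V/W_n\geq d^{(k-\eta)m}.$$
\end{thm}

\subsection{Equidistribution of level sets}
Let $\sK_v$ be the set of points of $Z_0$ with bounded $g$-orbit at the place $v$. By (W3) it is compact. Fix an archimedean place $v_0$, which we omit from the notation. Let $\mu$ be the equilibrium measure of $g$ on $\overline{Z_0}(\C)$. It is an invariant probability measure, it has constant Jacobian $d^k$, and it gives no mass to proper subvarieties.

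Define the rotations $r_\theta(y):=(\exp(\sqrt{-1}a_i\theta)y_i)_i$ of $\C^M$. They form a compact group, and $g\circ r_\theta=r_{d\theta}\circ g$. They preserve $\sK$ and $\mu$. On $\{u>0\}$, define
$$Y_n:=\big((x_i\circ\gamma_n)\exp(-a_id^nu)\big)_{1\leq i\leq M}.$$
By (\ref{bound}), all the $Y_n$ take their values in a fixed ball. By (W1),
\begin{equation}\label{almost}
Y_{n+1}=g(Y_n)+O(\exp(-d^nu/\ell)).
\end{equation}
Let $s_n\leq 1$ satisfy $d^ns_n\to\infty$. By (\ref{almost}), every accumulation point of the sets $Y_n(\{u=s_n\})$ has a bounded $g$-orbit. By (W4), Lemma \ref{green}(i) and the maximum principle, such a point lies in $Z_0$. Hence it lies in $\sK$.

The same argument applies at a finite place $v$. There one replaces $Y_n(z)$ by the multiplicative seminorm
$$\textstyle\sum_\kappa\sigma_\kappa\longmapsto\max_\kappa|\sigma_\kappa(\gamma_n(z))|_v\exp(-\kappa d^nu_v(z)),$$
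where $\sigma_\kappa$ has weight $\kappa$. So, for every place $v$ and every homogeneous $\sigma$,
\begin{equation}\label{sup}
\limsup_n\max_{u_v=s_n}|\sigma\circ\gamma_n|_v\exp(-a(\sigma)d^ns_n)\leq\sup_{\sK_v}|\sigma|_v.
\end{equation}

\begin{lem}\label{equi}
Let $\varphi$ be a smooth rotation-invariant function on $\C^M$ with compact support, and let $\rho>0$. There are a homogeneous $\sigma\notin I_0$ and $\epsilon\in(0,1)$ with the following property. If, along a sequence of integers $n\to\infty$, we have $d^ns_n\to\infty$ and $s_n(1+\tau_n(\sigma))\leq\epsilon$, then
$$\liminf\int\varphi(Y_n)\,d\omega^{s_n}\geq\int\varphi\,d\mu-\rho.$$
\end{lem}
\proof[Proof of Lemma \ref{equi}]
The canonical height of $\overline{Z_0}$ for $g$ is zero. Multiply the canonical metric of $\sO(1)$ at $v_0$ by $\exp(-t\varphi)$, with $t>0$ small. We apply Yuan's lower bound for the arithmetic volume of the perturbed bundle and the adelic Minkowski theorem \cite[Section 3]{Yuan}. They give $D\geq1$ and a polynomial $\sigma\in K[x]$ of degree at most $D$, not in $I_0$, such that
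\begin{equation}\label{small}
\sum_vn_v\log N_v(\sigma)\leq-n_{v_0}Dt\Big(\int\varphi\,d\mu-\rho/2\Big).
\end{equation}
Here $N_v(\sigma)=\sup_{\sK_v}|\sigma|_v$ for $v\neq v_0$, and $N_{v_0}(\sigma)=\sup_{\sK}|\sigma|\exp(-Dt\varphi)$. These norms are invariant under the elements of norm one of the torus defined by the weights. So they do not increase when we replace $\sigma$ by a homogeneous component, and we may assume that $\sigma$ is homogeneous.

Let $S$ be a finite set of places, containing the archimedean ones, outside of which $N_v(\sigma)=1$ and $\|\sigma(x)\|_v\leq1$. Apply Lemma \ref{green}(ii) to $\sigma(x)$, with $s=0$ for $v\notin S$ and $s=s_n$ for $v\in S$. By Lemma \ref{green}(i),
$$s_n\Big(a(\sigma)d^n-\frac1e\sum_jk_j\Big)\leq s_n(\tau_n(\sigma)+C_\sigma)\leq(1+C_\sigma)\epsilon.$$
We use (\ref{sup}) for $v\in S\setminus\{v_0\}$. At $v_0$ we use that the values of $Y_n$ accumulate on $\sK$, where $\log|\sigma|\leq\log N_{v_0}(\sigma)+Dt\varphi$. The product formula then gives
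$$0\leq\sum_vn_v\log N_v(\sigma)+n_{v_0}Dt\liminf\int\varphi(Y_n)\,d\omega^{s_n}+\epsilon(1+C_\sigma)\sum_{v\in S}n_v.$$
By (\ref{small}), it remains to choose $\epsilon$ small.
\endproof

\subsection{Proof of Theorem \ref{count}}
\proof[Proof of Theorem \ref{count}]
\textbf{Step 1: the constants.} Set $c_0:=1/(4e)$. Choose $\beta>0$ such that, for large $m$,
\begin{equation}\label{beta}
d^{-k(1-2\beta)m}\sum_{i\leq2\beta m}\binom mi\leq c_0d^{-(k-\eta)m}.
\end{equation}
Choose disjoint compact sets $P_1,\dots,P_L\subseteq Z_0(\C)$, on each of which $g$ is injective and \'etale, whose union has measure at least $1-\beta c_0/2$. Let $\rho_0>0$ be a lower bound for their mutual distances, and set $\rho:=\beta c_0\rho_0^2/32$.

Let $\varphi_0$ be a function as in Lemma \ref{equi} which equals $|y|^2$ on a ball containing $\sK$ and the values of all $Y_n$. Let $\sigma_*$ and $\epsilon$ be given by Lemma \ref{equi} for $\varphi_0$ and $\rho$.

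Fix a large $m$. It is enough to prove the bound along some subsequence of any given sequence $n\to\infty$ in $\sN$. We may assume that $W_n$ converges to a graded subspace $W$ of $V\otimes\C$ of the same dimension.

\medskip
\textbf{Step 2: coupling two levels.} Set $s:=\epsilon/\Delta_n$. By (W4) and (\ref{shift}), $\Delta_n=o(d^n)$, so $d^ns\to\infty$. By (W4) and a diagonal argument, we can choose $s'=s'_n$ such that
$$d^ns'\to\infty,\qquad s'/s\to0,\qquad s'\tau_n(\sigma)\to0\ \text{ for all homogeneous }\sigma\notin I_0.$$

Let $z$ be a random point of law $\omega^s$. Run a Brownian motion from $z$ until it leaves $\{u>s'\}$, at a point $z'$. By the Markov property, $z'$ has law $\omega^{s'}$. Let $\theta$ be the variation of a harmonic conjugate $u^*$ of $u$ along the path. The functions $(x_l\circ\gamma_{n+i})\exp(-a_ld^{n+i}(u+\sqrt{-1}u^*))$ are locally holomorphic and bounded. So they define bounded martingales, and
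\begin{equation}\label{mart}
\E\,|r_{-d^{n+i}\theta}Y_{n+i}(z')-Y_{n+i}(z)|^2=\E\,|Y_{n+i}(z')|^2-\E\,|Y_{n+i}(z)|^2.
\end{equation}
Since $0\leq g_1(z)\leq s$, Equality (\ref{meang}) shows that the event $\mathcal G=\{g_1(z)\geq s/(2e)\}$ has probability at least $2c_0$.

Apply one independent uniform rotation to both $Y_n(z)$ and $r_{-d^n\theta}Y_n(z')$. Pass to a subsequence along which the joint law of these two points and of the indicator of $\mathcal G$ converges. We get random points $y,y'\in\sK$ and an event, still called $\mathcal G$, of probability at least $2c_0$.

By Lemma \ref{equi}, applied to all test functions, $y'$ has law $\mu$. By (\ref{almost}), (\ref{mart}), and Lemma \ref{equi} for $\varphi_0$ at the times $n+i$,
\begin{equation}\label{close}
\E\,|g^i(y')-g^i(y)|^2\leq\rho\qquad(0\leq i\leq m).
\end{equation}

Let $\sigma\in W_n$ be homogeneous. The maximum principle on $\{u>s'\}$ gives
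$$|\sigma(Y_n(z))|\leq\exp\big(-m^3\Delta_n\,g_1^{s'}(z)\big)\max_{u=s'}|\sigma(Y_n)|.$$
On $\mathcal G$ we have $g_1^{s'}(z)\geq g_1(z)-s'\geq s/(3e)$ for large $n$. Now let $n\to\infty$. There are $O(m^2d^m)$ weights in $V$, and a homogeneous component of a polynomial has no larger supremum on $\sK$ than the polynomial. So, almost surely on $\mathcal G$,
\begin{equation}\label{schwarz}
|\sigma(y)|\leq C_1m^2d^m\exp(-\epsilon m^3/(3e))\sup_{\sK}|\sigma|\quad\text{for all }\sigma\in W.
\end{equation}
Here and below, the constants $C_i$ do not depend on $m$.

\medskip
\textbf{Step 3: many separated orbits.} Call an index $i<m$ \emph{bad} if $g^i(y')\notin P_1\cup\dots\cup P_L$, or if $|g^i(y)-g^i(y')|>\rho_0/4$. By (\ref{close}), each index is bad with probability at most $\beta c_0$. So there is an event $\mathcal E\subseteq\mathcal G$ of probability at least $c_0$ on which (\ref{schwarz}) holds and at most $\beta m$ indices are bad.

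Take a maximal family of outcomes $(y_l,y_l')$, $1\leq l\leq M_1$, in $\mathcal E$ such that
$$\max_{i<m}|g^i(y_l)-g^i(y_{l'})|\geq\rho_0/2\quad\text{for }l\neq l'.$$
For every outcome $(y,y')$ in $\mathcal E$, there is $l$ with $|g^i(y)-g^i(y_l)|<\rho_0/2$ for all $i<m$. Then $g^i(y')$ and $g^i(y_l')$ lie in the same set among $P_1,\dots,P_L$ for at least $(1-2\beta)m$ indices.

For a Borel set $F$ we have $\mu(g^{-1}F)=\mu(F)$ and $\mu(P_b\cap g^{-1}F)\leq d^{-k}\mu(F)$. So the points whose itinerary is prescribed at $I$ indices form a set of measure at most $d^{-kI}$. By (\ref{beta}), $M_1\geq d^{(k-\eta)m}$. We keep only $M_2:=\lceil d^{(k-\eta)m}\rceil$ of the points $y_l$.

\medskip
\textbf{Step 4: peak polynomials.} With the standard Hermitian product, set
$$\sigma_l(x):=\prod_{i<m}\big(1+\langle g^i(x),g^i(y_l)\rangle\big)^{C_2m},$$
where $C_2$ is a large integer. For large $m$ we have $\sigma_l\in V\otimes\C$, and $\sup_\sK|\sigma_l|\leq\exp(C_3m^2)$.

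The matrix $(\sigma_l(y_{l'}))$ is Hermitian, with diagonal entries at least $1$. Rescale it symmetrically so that its diagonal entries equal $1$. The orbits of the $y_l$ are separated and stay in the compact set $\sK$. So, if $C_2$ is large, the other entries have modulus at most $1/(2M_2)$. Hence the least eigenvalue of $(\sigma_l(y_{l'}))$ is at least $1/2$.

If $\sigma=\sum b_l\sigma_l$ with $\sum|b_l|^2=1$, we get $\max_l|\sigma(y_l)|\geq1/(2M_2)$ and $\sup_\sK|\sigma|\leq M_2\exp(C_3m^2)$. For large $m$, this and (\ref{schwarz}) show that $\sigma\notin W$. So the $\sigma_l$ are linearly independent modulo $W$, and $\dim V/W_n\geq M_2$.
\endproof

\section{Orbits which are dense in a surface}\label{secsurf}
\subsection{Invariant valuations}
For a finite map $h$ and a valuation $w$, set $h_*w(Q):=w(Q\circ h)$. A quasi-monomial valuation on a surface is either divisorial or \emph{irrational}. In the second case it is monomial at a point of a smooth model, with $\Q$-independent weights.

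\begin{lem}\label{val}
Let $h$ be a finite endomorphism of degree $d^2$ of a normal projective surface $X$. Let $p$ be a fixed point which is smooth or a rational singularity. Let $w$ be a quasi-monomial valuation centered at $p$ with $h_*w=dw$.
\begin{enumerate}
\item[(i)] If $w$ is irrational, then $h_*w'=dw'$ for all monomial valuations $w'$ with nearby weights.
\item[(ii)] If $w=\ord_E$, then $h^{-1}(p)=\{p\}$, and there is a normal projective model $X'\to X$ with $E$ as its only exceptional curve, to which $h$ lifts with $h^*E=dE$.
\end{enumerate}
\end{lem}
\proof[Proof of Lemma \ref{val}]
(i) Let $w$ be monomial in $(\zeta_1,\zeta_2)$. The dominant terms of the numerator and of the denominator of $\zeta_i\circ h$ are single monomials, whose ratio is a multiple of $\zeta_i^d$. They remain dominant for nearby weights, and the center of $h_*w'$ is that of $w$. So $h_*w'=dw'$ if $w'$ is irrational. The other $w'$ follow by continuity.

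(ii) Let $\fa_j=\{w\geq j\}\subseteq\sO_{X,p}$. Since $p$ is a rational singularity, for $j$ divisible enough the blow-up $X'$ of $\fa_j$ is normal, has $E$ as its only exceptional curve, and satisfies $\fa_{j}\sO_{X'}=\sO(-jE)$ \cite{Lip}. We have $h^*\fa_j\subseteq\fa_{dj}$. The multiplicities of these two ideals are $\deg_p(h)$ and $d^2$ times that of $\fa_j$, where $\deg_p(h)\leq d^2$ is the local degree. So $\deg_p(h)=d^2$, and the two ideals have the same integral closure by Rees's theorem. Hence $h$ lifts to $X'$.
\endproof

Assume now that $k=2$. An \emph{equivariant model} is a normal projective compactification $X$ of ${\rm Spec}\,A$ to which $f$ extends, with an effective ample Cartier divisor $B$, supported on the whole boundary, such that $f^*B=dB$. The normalization of $\overline Z$ is one. After passing to an iterate, every component $E$ of $B$ satisfies $f^*E=dE$.

Replace $B$ by a very ample multiple giving a projectively normal embedding, and let $1,x_1,\dots,x_M$ be a basis of $H^0(X,B)$. Then
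$$\max_ik_j(x_i\circ\gamma_n)=d^n\,\ord_{q_j}\gamma^*B.$$
By Lemma \ref{green}(i), the number $b:=\ord_{q_j}(\gamma^*B)/e_j$ does not depend on $j\in J$. So (W1) and (W2) hold with all weights equal to $b$. The center $\gamma_n(q_1)\in B$ is the direction of the leading point. Hence it is preperiodic.

\begin{lem}\label{model}
After passing to an iterate, there is an equivariant model on which $\gamma(q_1)$ does not belong to a finite totally invariant set.
\end{lem}
\proof[Proof of Lemma \ref{model}]
Start with any model $(X,B)$. We may assume that $p=\gamma(q_1)$ satisfies $f^{-1}(p)=\{p\}$, and that $f$ fixes the local branches of $B$ at $p$. A theorem of Nakayama \cite{Nak} says that a normal surface germ with a non-invertible finite endomorphism, together with a totally invariant reduced curve, is a log canonical pair. As $p\in B$, it follows that $p$ is a quotient singularity or a smooth point.

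Resolve $(X,B)$ at $p$, and keep blowing up the center of the branch $\gamma$ at $q_1$. Let $E_0$ be a local branch of $B$ at $p$. The dual graphs are trees. The paths from $E_0$ to the successive last exceptional curves form a half-line of quasi-monomial valuations $w_t$, $t\geq 0$. We normalize them by $w_t(B)=1$. For $Q\in A$, we have $w_t(Q)\to\infty$ as $t\to\infty$ if and only if $Q\circ\gamma=0$. Say that $w_t$ is \emph{fixed} if $f_*w_t=dw_t$. The valuation $w_0$ is fixed.

\emph{Claim.} Let $w_t$ be fixed and divisorial, with curve $E$. Let $p'\in E$ be the point through which the path continues. If $p'$ is fixed by $f|_E$ with local degree $d$, then $w_{t'}$ is fixed for $t'>t$ close to $t$.

Indeed, choose a smooth model and coordinates $(\zeta_1,\zeta_2)$ at $p'$ such that $E=\{\zeta_1=0\}$ and the next segment of the path is monomial. The pullback of $B$ has local equation $\zeta_1^{b_1}\zeta_2^{b_2}$ with $b_1>0$. For the rank two valuation $(\ord_E,\ord_{p'})$, the function $\zeta_2\circ f$ has value $(0,d)$, and $\zeta_1\circ f$ has value $(d,\alpha)$ for some $\alpha$. The relation $f^*B=dB$ gives $\alpha=0$. So, for $t'$ close to $t$, the valuations $f_*w_{t'}$ and $dw_{t'}$ have the same center and agree on $\zeta_1,\zeta_2$. We conclude as in Lemma \ref{val}(i).

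Let $t_0$ be the supremum of the $t$ such that the segment $[w_0,w_t]$ is fixed. By the Claim, $t_0>0$. If $t_0=\infty$, then $Q\circ\gamma=0$ implies $Q\circ f\circ\gamma=0$, so that $f(C)=C$. Hence $t_0<\infty$. By continuity $w_{t_0}$ is fixed, and by Lemma \ref{val}(i) it is divisorial. Let $\pi:X'\to X$ extract its curve $E$, as in Lemma \ref{val}(ii). With a boundary of the form $j\pi^*B-j'E$, this is an equivariant model.

The point of $E$ which points back to $w_0$ is fixed by $f|_E$. It has a finite backward orbit, since it lies on $E\cap E_0$. Suppose that the center of the branch on $X'$ belongs to a finite totally invariant set. Then the point $p'$ through which the path continues also has a finite backward orbit. The map $f|_E$ has degree $d\geq2$, so it has at most two such points. It permutes them and is totally ramified at them. So $p'$ is fixed with local degree $d$, and the Claim contradicts the definition of $t_0$.
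\endproof

\subsection{Proof of Theorem \ref{surface}}
\proof[Proof of Theorem \ref{surface}]
Assume that $k=2$, and take the model of Lemma \ref{model}. Replacing $\gamma$ by some $\gamma_n$ and $f$ by an iterate, we may assume that $p=\gamma(q_1)$ is fixed, with $\deg_p(f)\leq d^2-1$. The intersection of two components of $B$ is a finite totally invariant set. So $p$ lies on a single component $E$. Let $Z_0\subseteq\A^M$ be the cone over $E$. Then (W3) holds. The first half of (W4) holds because $B$ is supported on $E$ near $p$.

We prove the second half. Let $\xi$ be a typical point for a limit measure (Section \ref{seclimit}). The center of the valuation $-\xi$ lies in $B$ and contains $p$, so it is $E$ or $p$. Suppose that it is $p$ with positive probability. By Poincar\'e recurrence, there are $c>0$ and infinitely many $m$ such that $-T^m\xi\geq c$ on the maximal ideal of $p$. Let $\fa$ be a parameter ideal contained in the $L$-th power of this maximal ideal. Then $(f^m)^*\fa$ has colength $O((d^2-1)^m)$ at $p$, which is less than $h^0(d^mB)$ for large $m$. So some nonzero section $Q$ of $d^mB$ lies in $(f^m)^*\fa$, and $\xi(Q)\leq(b-cL)d^m$. For large $L$ this contradicts (\ref{lower}). Hence $-\xi$ is almost surely the multiple of $\ord_E$ taking the value $b$ on $B$. This gives (W4).

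Take a nonprincipal ultrafilter on $\sN$. For $\sigma,\sigma'\notin I_0$ of the same weight, the class of the sequence $\tau_n(\sigma)-\tau_n(\sigma')$ depends only on $\sigma/\sigma'\in\Qb(E)$, by (W4). This defines a valuation on $\Qb(E)$, with values in an ultrapower of $\R$ and centered at $p$. It is a multiple of $\ord_{\tilde p}$ for a point $\tilde p$ of the normalization of $E$. So there is a sequence $\delta_n\geq c>0$ such that, for each homogeneous $\sigma\notin I_0$,
$$\tau_n(\sigma)=\delta_n\,\ord_{\tilde p}(\sigma)$$
for almost all $n$ in the sense of the ultrafilter.

Since $f^*E=dE$, the local degree of $(f|_E)^i$ at $\tilde p$ is at most $d^{-i}\deg_p(f^i)\leq\theta^i$, where $\theta:=(d^2-1)/d<d$. Apply Theorem \ref{count} with $\eta$ such that $\theta d^\eta<d$. By (\ref{shift}), $\Delta_n\leq C\theta^m\delta_n$, with $C$ independent of $m$. In each of the $O(m^2d^m)$ weights of $V$, it suffices to impose $O(m^3\theta^m)$ conditions at $\tilde p$ to lie in $W_n$. Hence
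$$d^{(2-\eta)m}\leq\dim V/W_n=O(m^5\theta^md^m),$$
which is false for large $m$.
\endproof

\section{Orbits which are dense in $\A^3$}\label{secthree}
By Theorem \ref{surface}, it remains to exclude the case $Z=\A^3$, which we now assume. We use two results on endomorphisms of projective space.
\begin{itemize}
\item Only finitely many subvarieties are totally invariant under some iterate \cite[Corollary 6.5]{DS}.
\item An irreducible totally invariant subvariety is linear \cite{LM}.
\end{itemize}
By the first one, we may assume that every linear subspace of $\P^3$ which is totally invariant under an iterate of $f$ is totally invariant under $f$.

\subsection{Minimal weights}
Let $x_0,\dots,x_3$ be a basis of the linear forms on $\P^3$ with $H_\infty=\{x_0=0\}$. On $\A^3$ we set $x_0=1$. Real weights $a_0=0,a_1,a_2,a_3$ are \emph{compatible} if every monomial of $f^*x_i$ has weight at most $da_i$. For instance, $(0,1,1,1)$ is compatible. For compatible weights, let $g$ be the leading part of $f$, with $g^*x_0=x_0^d$. Let $V_\lambda$ be the span of the $x_i$ of weight $\lambda$; we call it a \emph{block}. We record three facts.

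\smallskip
(a) \emph{The map $g$ is an endomorphism of $\P^3$.} The resultant of the forms $t^{da_i}(f^*x_i)(t^{-a_0}x_0,\dots,t^{-a_3}x_3)$ does not depend on $t$, and these forms tend to the $g^*x_i$ as $t\to0$.

\smallskip
(b) Modulo the variables of weight $<\lambda$, both $f^*$ and $g^*$ induce the same map $f_\lambda^*:V_\lambda\to{\rm Sym}^dV_\lambda$. Since $f$ is finite, induction on $\lambda$ shows that the forms in $f_\lambda^*V_\lambda$ have no nontrivial common zero, and that \emph{the zero set of the variables of weight $\leq\lambda$ is totally invariant under $f$.}

\smallskip
(c) \emph{The number $\kappa_j:=\max_{0\leq i\leq 3}\big(k_j(x_i\circ\gamma_n)/(e_jd^n)-a_i\big)$ depends neither on $n$ nor on $j\in J$.} Indeed, the coefficients of $t_j^{-(a_i+\kappa_j)e_jd^n}$ in the $x_i\circ\gamma_n$ form a nonzero vector. Its image under $g$ is nonzero by (a), and it is the corresponding vector at time $n+1$. So $\kappa_j$ does not depend on $n$. By Lemma \ref{green}(i), it does not depend on $j$.

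\smallskip
Compatible weights are \emph{admissible} if $\kappa_1=0$. By (c), this is equivalent to (W2), and it can be checked at one time $n$ and on the branch $q_1$. Admissibility depends only on the filtration which the weights define on linear forms. By (b), the flags of these filtrations belong to a finite set. Choose a basis adapted to each flag. In each of these bases, the admissible weights form a rational polyhedron, and they are bounded from below by (\ref{dml}). So there are \emph{rational} admissible weights which minimize $\sum a_i$. We fix them.

The weights define an action of $\G_m$ on $\P^3$. Say that a nonzero graded space $U$ of linear forms is \emph{stable} if $g^*U\subseteq{\rm Sym}^dU$. Then
\begin{equation}\label{nostable}
\text{no stable space vanishes at a leading point $p_n$.}
\end{equation}
Otherwise, we may choose the basis so that $U$ is spanned by some of $x_1,x_2,x_3$, and lower their weights by a small number. The new weights are compatible because $U$ is stable. They are admissible because $\tau_n>0$ on the homogeneous elements of $U$. This contradicts minimality.

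The lowest and the highest blocks are stable. They are distinct, because some $x_i$ has a pole at $q_1$. By (\ref{nostable}), $p_n$ has a nonzero component in each of them. So its $\G_m$-orbit is a curve. Replacing $\gamma$ by some $\gamma_n$, we may assume that $p:=p_0$ is periodic.

\begin{lem}\label{nosurface}
No irreducible $\G_m$-invariant surface through $p$ is totally invariant under an iterate of $g$.
\end{lem}
\proof[Proof of Lemma \ref{nosurface}]
Such a surface is a plane $\{x=0\}$, with $x\in V_\lambda$ for some $\lambda$. Its preimage under $g$ is also such a plane, so $g^*x=c\,x'^d$ with $x'\in V_\lambda$. By (b), the zero set of $x$ and of the variables of weight $<\lambda$ is totally invariant under an iterate of $f$, hence under $f$. So $f_\lambda^*x$ is a multiple of $x^d$, and $x'$ is a multiple of $x$. Then the line spanned by $x$ is stable, against (\ref{nostable}).
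\endproof

\subsection{Growth of multiplicities}
For a fixed point $p$ of a map $h$ of a smooth surface, let $c(h)$ be the order at $p$ of the pullback of the maximal ideal. The sequence $c(h^m)$ is supermultiplicative. Its \emph{attraction rate} is $\lim c(h^m)^{1/m}$. The next lemma is close to the description of exceptional sets in \cite{FJ03}, and its last step is a case of \cite{DJ}. We include a proof.

\begin{lem}\label{pencil}
Let $h$ be an endomorphism of $\P^2$ of degree $d\geq2$, and let $p$ be a fixed point of attraction rate $d$. If $p$ lies on no curve which is totally invariant under an iterate, then $h$ preserves the pencil of lines through $p$.
\end{lem}
\proof[Proof of Lemma \ref{pencil}]
By \cite[Theorem 4.2]{FJ07}, there is a valuation $w$ centered at $p$ with $h_*w=dw$, and one of the following holds. Either $w$ is quasi-monomial, or there is a quasi-monomial valuation $w'$ such that $d^{-1}h_*w'>w'$ in the valuative tree. The volume of valuations is strictly decreasing on the tree. On the other hand, comparing colengths of valuation ideals gives
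$$\vol(w')\leq\deg_p(h)\,\vol(h_*w')\leq\vol(d^{-1}h_*w').$$
So the second case is impossible. By Lemma \ref{val}, we may assume that $w=\ord_E$, and $h$ lifts to a normal $\Q$-factorial surface $X$ of Picard number two. There $h^*$ is multiplication by $d$ on numerical classes.

Let $R$ be the extremal ray of the cone of curves which does not contain $E$. We have $R\cdot E>0$ and $R^2\leq0$. If $R^2<0$, then $R$ is spanned by a curve, which is totally invariant and meets $E$. This is excluded. So $R^2=0$ and $R$ is nef. By the logarithmic ramification formula, $-(K_X+E)$ is numerically equivalent to an effective $\Q$-divisor. Hence $K_X\cdot R<0$. By the contraction theorem \cite{Fuj}, $R$ defines a fibration of $X$ over a curve. It gives an $h$-invariant pencil on $\P^2$ whose only base point is $p$, and $h$ has degree $d$ on its general member.

The associated foliation has tangent bundle $\sO(1-i)$ for some $i\geq0$. The differential of $h$ gives a nonzero map $\sO(1-i)\to\sO(d(1-i))$, so $i\leq1$. Suppose that $i=1$. Then the foliation is generated by a global vector field with isolated zeros, which $h$ sends to a multiple of itself. As the leaves are algebraic, this field is semisimple or nilpotent. In the first case the pencil has two base points. In the second case $h$ has degree one on a general leaf. Both are impossible. So $i=0$, and the pencil consists of lines.
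\endproof

Let $O$ be the $\G_m$-orbit of $p$, and let $\fp\subseteq\Qb[x_1,x_2,x_3]$ be its ideal, which has height two. For a homogeneous polynomial, the multiplicity $\mult_O$ along $O$ is the multiplicity at $p$.

\begin{lem}\label{mult}
Replace $f$ by an iterate so that $g(p)=p$. There is $\theta\in(1,d)$ such that $\mult_O(\sigma\circ g^m)=O(\theta^m)$ for every nonzero homogeneous $\sigma$.
\end{lem}
\proof[Proof of Lemma \ref{mult}]
\textbf{Step 1.} Before passing to the iterate, let $j$ be the period of $p$. We show that the attraction rate of $g^j$ along $O$, defined with the ideal $\fp$, is less than $d^j$. It is clearly at most $d^j$. Assume that equality holds.

Suppose that an extreme block has dimension two. Then $g$ induces a map on the associated projective line. The image of $p$ is fixed by the $j$-th iterate of this map, with local degree $d^j$. So it is totally invariant, which contradicts Lemma \ref{nosurface}. There remain two cases.
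\begin{itemize}
\item One extreme block has dimension three. Let $h$ be the map induced on the associated $\P^2$, and let $p'$ be the image of $p$.
\item Both extreme blocks have dimension one. They are spanned by $y_0,y_3$ with $g^*y_i=y_i^d$. The plane $\Pi=\{y_0=y_3\}$ is invariant and transverse to the orbits in $\{y_0y_3\neq0\}$. Let $h=g|_\Pi$, and let $p'$ be a periodic point of the finite set $O\cap\Pi$.
\end{itemize}
In both cases the cycle of $p'$ has maximal attraction rate. By Lemma \ref{nosurface}, it meets no curve which is totally invariant under an iterate of $h$. By Lemma \ref{pencil}, an iterate of $h$ preserves the pencil of lines through each point of the cycle. If the cycle had two points, the line joining them would be totally invariant under this iterate. So $p'$ is fixed, and by Lemma \ref{pencil} again, $h$ preserves the pencil of lines through $p'$.

In the first case, the forms of the block which vanish at $p'$ form a stable space. In the second case, $g$ has multiplicity $d^2$ along $O$ and degree $d$ on $O$. So $\overline O$ is totally invariant, hence a line. This means that $p$ has no component in the middle blocks. Let $U$ be the sum of these blocks. For homogeneous $x\in U$, the restriction of $g^*x$ to $\Pi$ lies in ${\rm Sym}^dU$. In a monomial of $g^*x$, the exponents of the middle variables determine those of $y_0$ and $y_3$. So no cancellation occurs on $\Pi$, and $U$ is stable. Both cases contradict (\ref{nostable}).

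\medskip
\textbf{Step 2.} Now assume that $g(p)=p$. Set $w_m:=g^m_*\ord_O$ and $c_m:=w_m(\fp)$. By Step 1, $c_m\leq\theta_1^m$ with $\theta_1<d$.

Let $r_l$ be the largest ramification index of $g^l$ along a surface containing $O$. There are finitely many critical surfaces, and they are $\G_m$-invariant. One which is not periodic occurs at most once in an orbit. A periodic one through $p$, of period $i$, has index less than $d^i$ under $g^i$, by Lemma \ref{nosurface}. So $r_l<d^l$ for some $l$, which we fix.

Let $A_m$ be the log discrepancy of $w_m$, and let $J_l$ be the Jacobian of $g^l$. Then $A_{m+l}=A_m+w_m(J_l)$. Take a log resolution of $\fp$ and $J_l$ over the generic point of $O$, on which the strict transforms of the components of $J_l$ are disjoint. The exceptional part of $J_l$ contributes at most $Cc_m$ to $w_m(J_l)$. The center of $w_m$ meets at most one strict transform, whose equation has value at most $A_m$. Hence
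$$A_{m+l}\leq r_lA_m+Cc_m.$$
This is the mechanism of \cite{FJ03}. It gives $A_m=O(\theta^m)$ for some $\theta<d$. Finally, Izumi's inequality gives $\mult_O(\sigma\circ g^m)=w_m(\sigma)\leq A_m\mult_O(\sigma)$.
\endproof

From now on $g(p)=p$. We use twice the following estimate. Let $\mathfrak P$ be a homogeneous prime ideal of height $c$ in a weighted polynomial ring, which defines the closure of an orbit. Let $P\in\mathfrak P$ be nonzero and homogeneous. Then, in each weight,
\begin{equation}\label{length}
\text{the ideal $(P^i)+\mathfrak P^{i'}$, localized at $\mathfrak P$, has codimension at most }i\,\mult_{\mathfrak P}(P)\,i'^{\,c-1}.
\end{equation}
Indeed, this number bounds the length of the quotient, and the graded pieces of the graded residue field have dimension at most one.

\begin{lem}\label{wfour}
Condition (W4) holds with $Z_0=\A^3$.
\end{lem}
\proof[Proof of Lemma \ref{wfour}]
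Fix a limit measure. For a typical $\xi$, the homogeneous $\sigma$ with $\xi(\sigma)<a(\sigma)$ generate a prime ideal $\fq(\xi)\subseteq\fp$. Its zero set is sent by $g$ onto that of $\fq(T\xi)$. If $\fq(\xi)=0$, then $\xi$ is the weighted degree. So it is enough to show that $\fq(\xi)=0$ almost surely.

Add a variable $t$ of weight $1/\ell$. For a homogeneous $H\in\Qb[x,t]$ of weight $\kappa$, set $\tilde\xi(H):=\kappa-\xi(H|_{t=1})\geq0$. This defines a valuation on $\Qb[x,t]$ centered at $(\fq(\xi),t)$. Homogenizing the $f_i$ to weight $da_i$, and sending $t$ to $t^d$, we get a finite endomorphism $\tilde f$ of $\A^4$ which restricts to $g$ on $\{t=0\}$.

\medskip
\textbf{Case 1: $\fq(\xi)=\fp$ with positive probability.} Fix a nonzero homogeneous $\sigma_1\in\fp$. By Poincar\'e recurrence, there are $c>0$ and infinitely many $m$ with $a(\sigma_1)-T^m\xi(\sigma_1)\geq c$. Let $P=\sigma_1\circ\tilde f^m$ and $\mathfrak P=(\fp,t)$. Then $\tilde\xi(P)\geq cd^m$, and $\mult_{\mathfrak P}(P)=O(\theta^m)$ by Lemma \ref{mult}.

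Homogenize the polynomials of degree at most $d^m$ to a common weight $O(d^m)$. For any fixed $L$, Estimate (\ref{length}) shows that the condition $\tilde\xi\geq Ld^m$ has codimension $O(\theta^md^{2m})$. These polynomials form a space of dimension at least $d^{3m}/6$. So, for large $m$, a nonzero one satisfies the condition. For large $L$ this contradicts (\ref{lower}).

\medskip
\textbf{Case 2: $\fq(\xi)=(\sigma_0)$ has height one with positive probability.} There are countably many such ideals. By recurrence, the surface $S=\{\sigma_0=0\}$ is almost surely periodic. Passing to an iterate, assume that $g(S)=S$. By Lemma \ref{nosurface}, $g^{-1}(S)$ has another component $S'$.

The prime ideals of $S$ and $S'$ in $\Qb[x,t]$ lie over the same prime of $\tilde f^*\Qb[x,t]$, so they are conjugate in a Galois closure. Hence there is a valuation centered on $S'$ which agrees with $\tilde\xi$ on $\tilde f^*\Qb[x,t]$. Dehomogenizing, we get a function $\xi'$ on $\Qb[x]$, with $-\xi'$ a valuation, such that
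$$\xi'=\xi\text{ on }f^*\Qb[x],\qquad\xi'(\sigma_0)=a(\sigma_0)=\xi(\sigma_0)+c,\quad c>0.$$

Let $R_D$ be the space of polynomials of degree at most $D$. Let $\Sigma_D(\xi)$ be the minimum, over the bases of $R_D$, of the sum of the values of $\xi$. Set
$$s(\xi):=\limsup_D\frac{\Sigma_D(\xi)}{D\dim R_D}.$$
By (\ref{lower}), $s$ is a bounded measurable function. The homogeneous coordinate ring of $\P^3$ is free over its image under $f^*$. Hence $R_D=\bigoplus_i b_i\,f^*R_{D_i}$, with finitely many $b_i$ and $D_i=D/d+O(1)$. Using bases adapted to $T\xi$, we get
$$\Sigma_D(\max\{\xi,\xi'\})\leq(s(T\xi)+o(1))\,D\dim R_D.$$
On the other hand, let $i=\lfloor D/(2\deg\sigma_0)\rfloor$. On the subspace $\sigma_0^i\,f^*R_{\lfloor D/2d\rfloor}$ of $R_D$ we have $\xi=\max\{\xi,\xi'\}-ic$, and this subspace has dimension comparable to $\dim R_D$. Therefore $s(\xi)<s(T\xi)$. This holds on an invariant set of positive measure, which contradicts the invariance of the measure.
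\endproof

\subsection{Proof of Theorem \ref{main}}
\proof[Proof of Theorem \ref{main}]
By (a) and Lemma \ref{wfour}, we have a weighted system with $k=3$. Take $\theta$ from Lemma \ref{mult}, choose $\eta>0$ with $\theta d^{2\eta}<d$, and apply Theorem \ref{count}. Below, $m$ is large and the implied constants do not depend on $m$.

Let $\delta_n$ be the minimum of $d^n/\ell$ and of the $\tau_n(\sigma)$, for homogeneous $\sigma\in\fp$. It is positive. By (\ref{shift}), it is nondecreasing in $n$. For large $n\in\sN$, it is attained by one of finitely many generators of $\fp$.

\medskip
\textbf{Case 1: for some nonzero homogeneous $\sigma$, the ratio $\tau_n(\sigma)/\delta_n$ is unbounded as $n\to\infty$ in $\sN$.} Take an ultrafilter on $\sN$ along which this ratio tends to infinity. The homogeneous polynomials for which the ratio tends to infinity generate a nonzero prime ideal strictly contained in $\fp$. So this ideal is principal, say $(\sigma_0)$. Along the ultrafilter, for every nonzero homogeneous $\sigma$,
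$$\tau_n(\sigma)=(\ord_{\sigma_0}(\sigma)+o(1))\,\tau_n(\sigma_0).$$
By (\ref{shift}) and Lemma \ref{mult}, $\Delta_n=O(\theta^m)\,\tau_n(\sigma_0)$. So $W_n$ contains all the multiples in $V$ of $\sigma_0^i$, for some $i=O(m^3\theta^m)$. Hence
$$d^{(3-\eta)m}\leq\dim V/W_n=O(m^7\theta^md^{2m}),$$
a contradiction.

\medskip
\textbf{Case 2: $\tau_n(\sigma_*)\leq C\delta_n$ for all large $n\in\sN$.} Since $\delta_n$ is nondecreasing and at most $d^n$,
$$\sum_{n<L}\log(\delta_{n+m}/\delta_n)\leq mL\log d+o(L)\quad\text{as }L\to\infty,$$
and the terms are nonnegative. So the set of $n$ with $\delta_{n+m}\leq d^{(1+\eta)m}\delta_n$ has positive lower density. Choose a large $n$ in this set such that $n,\dots,n+m\in\sN$. Then $\Delta_n=O(\delta_{n+m})$.

Fix a nonzero homogeneous $\sigma_1\in\fp$ and set $P:=\sigma_1\circ g^m$. By (\ref{shift}), $\tau_n(P)\geq\delta_{n+m}$. By Lemma \ref{mult}, $\mult_O(P)=O(\theta^m)$. Moreover, $\tau_n$ vanishes on the homogeneous polynomials outside $\fp$. So $W_n$ contains every homogeneous element of $V$ which lies in the localization at $\fp$ of $(P^i)+\fp^{i'}$, for some
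$$i=O(m^3),\qquad i'=O(m^3d^{(1+\eta)m}).$$
There are $O(m^2d^m)$ weights in $V$. By (\ref{length}),
$$d^{(3-\eta)m}\leq\dim V/W_n=O(m^8\theta^md^{(2+\eta)m}),$$
again a contradiction.

\medskip
One of the two cases always occurs. So the orbit of $C$ is not dense in $\A^3$. With Theorem \ref{surface}, this proves that (ii) implies (iii).
\endproof

\end{document}
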